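\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\mad}{\operatorname{mad}}
\newcommand{\og}{\operatorname{og}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\T}{^{\mathsf T}}

\title{A Circular Chen--Raspaud Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wu and Lu proved that graphs with odd girth at least $2k+1$ and maximum
average degree below $2+1/k$ map to the Kneser graph $KG(2k+1,k)$. We show
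that, for large girth, the same density forces a homomorphism to the odd
cycle $C_{2k+1}$. More generally, for all $a>2b$, a graph of sufficiently
large girth with $\mad(G)\le a/b$ has circular chromatic number at most
$a/b$. With no assumption on the girth, we prove that every graph critical
for circular $(a,b)$-coloring satisfies $2b|E|\ge a(|V|-1)+\Delta$. This
determines the least asymptotic density of $C_{2k+1}$-critical graphs up to
an error of $1/(4k^3)$.
\end{abstract}

\section{Introduction}

Graphs are finite and simple; multigraphs may have parallel edges but no
loops. We write $G\to H$ if there is a homomorphism from $G$ to $H$. The
maximum degree and the odd girth of $G$ are denoted by $\Delta(G)$ and
$\og(G)$, and $\mad(G)$ is the largest average degree of a nonempty subgraph
of $G$. For a vertex set $X$, let $e(X)$ count the edges with both ends in
$X$, and let $d(X)$ count those with exactly one end in $X$.

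Let $a$ and $b$ be positive integers with $a>2b$. The Kneser graph $KG(a,b)$
is the disjointness graph of the $b$-subsets of an $a$-set. The
\emph{circular clique} $K_{a/b}$ has vertex set $\Z_a$, with $i$ adjacent to
$j$ when $j-i\in\{b,\ldots,a-b\}$. A graph maps to $K_{a/b}$ exactly when its
circular chromatic number is at most $a/b$; see Zhu~\cite{Zhu}. The cyclic
intervals of length $b$ induce a copy of $K_{a/b}$ in $KG(a,b)$, and
$K_{(2k+1)/k}$ is the cycle $C_{2k+1}$. A graph is \emph{$H$-critical} if it
does not map to $H$ but all its proper subgraphs do.

Wu and Lu recently settled a conjecture of Chen and
Raspaud~\cite{ChenRaspaud}.

\begin{theorem}[Wu--Lu~\cite{WuLu}]\label{thm:WL}
For $k\ge2$, every graph $G$ with $\og(G)\ge2k+1$ and $\mad(G)<2+1/k$ maps to
$KG(2k+1,k)$.
\end{theorem}

The target has $\binom{2k+1}{k}$ vertices, and mapping to it is a relaxation
of mapping to $C_{2k+1}$. For the cycle itself the known density conditions
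are more restrictive. Borodin, Kim, Kostochka, and West~\cite{BKKW} proved
that $G\to C_{2k+1}$ if $G$ has girth at least $6k-2$ and
$\mad(G)<2+3/(5k-2)$. For $k=2$, Borodin et al.~\cite{BHIKW} treated
triangle-free graphs with $\mad(G)<12/5$, and Dvo\v{r}\'ak and
Postle~\cite{DvorakPostle} proved that a $C_5$-critical graph on $n\ge4$
vertices has at least $(5n-2)/4$ edges. For $k=3$, Postle and
Smith-Roberge~\cite{PostleSmithRoberge} obtained the bound $(17n-2)/15$ for
critical graphs other than $C_3$ and $C_5$.

In the other direction, subdividing the edges of Ore's $(2k+2)$-critical
graphs gives arbitrarily large $C_{2k+1}$-critical graphs with
\begin{equation}\label{eq:ore}
 \frac{k(2k+3)}{2k^2+2k-1}\,n-O(1)
 =\left(1+\frac1{2k}+\frac1{2k(2k^2+2k-1)}\right)n-O(1)
\end{equation}
edges. Whether these are the sparsest ones is a problem raised
in~\cite{DvorakPostle} for $k=2$ and in~\cite{PostleSmithRoberge} in general.
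It is the odd-cycle counterpart of the theorem of Kostochka and
Yancey~\cite{KostochkaYancey}.

Our first result gives the coefficient $1+1/(2k)$ for every $k$, and it
applies to every circular clique.

\begin{theorem}\label{thm:density}
Let $a>2b$. Every $K_{a/b}$-critical graph $G$ satisfies
\[
 2b\,|E(G)|\ge a\,(|V(G)|-1)+\Delta(G).
\]
\end{theorem}

For $C_5$ this contains the bound of Dvo\v{r}\'ak and Postle. For $C_7$ it
raises the coefficient from $17/15$ to $7/6$. For general $k$ the coefficient
is within $1/(4k^3)$ of the one in \eqref{eq:ore}. Equality holds for
$K_{a+1}$ when $b=1$. For the target $C_{2k+1}$ with $k\ge2$, it holds for
$C_{2k-1}$, and for the graph obtained from $K_{2k+2}$ by replacing each edge
by a path of length $2k-1$.

Theorem~\ref{thm:density} still allows critical graphs whose average degree
is slightly below $a/b$. Our main result excludes them when the girth is
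large.

\begin{theorem}\label{thm:main}
For all positive integers $a>2b$ there is an integer $g_0$ such that every
graph $G$ of girth at least $g_0$ with $\mad(G)\le a/b$ maps to $K_{a/b}$. In
particular, every graph of sufficiently large girth with $\mad(G)\le2+1/k$
maps to $C_{2k+1}$.
\end{theorem}

Thus, for large girth, Theorem~\ref{thm:WL} extends to all Kneser graphs
$KG(a,b)$ with $a>2b$, and only $a$ of their $\binom ab$ vertices are needed.
For $b=1$ the statement follows from Brooks' theorem. The constant $2+1/k$
cannot be replaced by $2+1/(k-1)$, even for the target $KG(2k+1,k)$
(Proposition~\ref{prop:sharp}). Hence the large-girth thresholds of the odd
cycle and of the Kneser graph are both $2+1/k+O(k^{-2})$.

Theorem~\ref{thm:main} does not contain Theorem~\ref{thm:WL}: it assumes
large girth, and we do not compute $g_0$. Under a hypothesis on the odd girth
alone, we reach every density below $2+1/k$ but not $2+1/k$ itself
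(Corollary~\ref{cor:oddgirth}).

The proofs build on a method recently introduced for flows. Using a
lattice-coset argument of Alon, Buci\'c, and Davies, Jafari showed that
$(4k+2)$-edge-connected graphs have circular flow number below $2+1/k$.
Naserasr~\cite{Naserasr}, whose account of this work we follow, gave a proof
by energy minimization and deduced that planar graphs of odd girth at least
$4k+3$ map to $C_{2k+1}$. Lemma~\ref{lem:weights} and the first inequality in
Lemma~\ref{lem:closest} are the versions of his lemmas for tensions instead
of flows. By themselves they lead to Theorem~\ref{thm:density} without the
term $\Delta(G)$.

Two further ingredients take us past that bound. First, integrality allows us
to relax all constraints at one vertex at once. This produces the term
$\Delta(G)$, and it forces a counterexample to Theorem~\ref{thm:main} to have
bounded degree and an expansion property. Second, we test the energy
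minimizer against two edges at a time, as in the Coulomb gap argument of
Efros and Shklovskii~\cite{EfrosShklovskii}. In a graph of large girth this
shows that few edges can be almost tight. An obstruction to coloring, on the
other hand, is a cycle of linear length on which nearly all edges are almost
tight.

\section{Tensions of least energy}\label{sec:tensions}

Fix $a>2b$ and put $\omega=2b/a$. Then $\omega\ge2/a$ and $1-\omega\ge1/a$. A
\emph{coloring} is a homomorphism to $K_{a/b}$, and \emph{critical} means
$K_{a/b}$-critical. A critical graph is connected and has minimum degree at
least two.

Let $H$ be a connected multigraph with at least two vertices, and fix a
reference orientation. A function $\varphi\in\R^{E(H)}$ is extended to both
orientations of each edge by changing its sign when the edge is reversed. For
an oriented edge $e$ from $u$ to $v$, put $\beta_e=\mathbf 1_v-\mathbf 1_u$,
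and let $\chi_e$ be the function equal to $1$ on $e$ and to $0$ on all other
edges. For $\theta\in\R^{V(H)}$, put $\nabla\theta(e)=\beta_e\T\theta$. Cycles
are always taken with a direction of traversal, which orients their edges.
Two parallel edges form a cycle.

Give the edges positive weights $c_e$, called \emph{conductances}, and define
\[
 \langle\varphi,\psi\rangle=\sum_{e}c_e\varphi(e)\psi(e),\qquad
 L=\sum_e c_e\beta_e\beta_e\T,\qquad
 Y(e,f)=\sqrt{c_ec_f}\;\beta_e\T L^{+}\beta_f,
\]
where $L^+$ is the pseudoinverse of $L$. In the orthonormal basis
$(\chi_e/\sqrt{c_e})$, the matrix $Y$ represents the orthogonal projection
$Q$ onto $\{\nabla\theta:\theta\in\R^{V(H)}\}$. Choose a spanning tree $T$ at
random with probability proportional to $\prod_{e\in T}c_e$. Kirchhoff's
formula states that $Y(e,e)=\Pr(e\in T)$; see Lyons and
Peres~\cite[Chapter~4]{LyonsPeres}.

The following fact about maximum-entropy distributions is standard;
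compare~\cite{Asadpour,Naserasr}. For an edge set $F$, write
$x(F)=\sum_{e\in F}x_e$.

\begin{lemma}\label{lem:weights}
Let $x\colon E(H)\to(0,\infty)$ satisfy $x(E(H))=|V(H)|-1$, and suppose that
$x(E(H[X]))<|X|-1$ whenever $2\le|X|<|V(H)|$. Then there are conductances
with $Y(e,e)=x_e$ for all $e$.
\end{lemma}

\begin{proof}
By Edmonds~\cite{Edmonds}, the convex hull of the spanning trees consists of
the nonnegative vectors $z$ with $z(E(H))=|V(H)|-1$ and
$z(E(H[X]))\le|X|-1$ for all nonempty $X$. So $x$ is an interior point of
this polytope relative to the hyperplane $z(E(H))=|V(H)|-1$. Hence, for some
$\varepsilon>0$, the function
\[
 \Phi(\lambda)=\log\sum_T\exp\lambda(T)-\sum_e\lambda_ex_e
\]
is at least $\varepsilon\|\lambda\|$ whenever $\sum_e\lambda_e=0$. Adding a
constant to all $\lambda_e$ does not change $\Phi$, so $\Phi$ attains its
minimum. At a minimum the vanishing of the gradient says that
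$\Pr(e\in T)=x_e$ for the conductances $c_e=\exp\lambda_e$.
\end{proof}

For $\tau\in\R^{E(H)}$, let
\[
 [\tau]=\{\tau+\nabla\theta+m:\theta\in\R^{V(H)},\ m\in\Z^{E(H)}\}.
\]
The image of $\nabla$ is a rational subspace, so $[\tau]$ is closed and has
an element of least norm.

\begin{lemma}\label{lem:closest}
Let $\varphi$ have least norm in $[\tau]$. For an oriented edge $e$, define
its \emph{slack} by
\[
 s(e)=\frac{1-Y(e,e)}2-\varphi(e).
\]
Then $s(e)\ge0$. If $e$ and $f$ are orientations of two different edges, then
\begin{equation}\label{eq:pair}
 Y(e,f)\le\sqrt{c_e/c_f}\;s(e)+\sqrt{c_f/c_e}\;s(f).
\end{equation}
\end{lemma}

\begin{proof}
Minimality gives $Q\varphi=0$. For $m\in\Z^{E(H)}$, the vector
$\varphi-(m-Qm)$ belongs to $[\tau]$. Comparing its norm with that of
$\varphi$, we obtain
\[
 2\langle\varphi,m\rangle\le\langle m,m\rangle-\langle Qm,m\rangle.
\]
For $m=\chi_e$ this reads $0\le2c_es(e)$. For $m=\chi_e+\chi_f$ it reads
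\[
 0\le2c_es(e)+2c_fs(f)-2\sqrt{c_ec_f}\,Y(e,f).\qedhere
\]
\end{proof}

\section{A partition inequality}\label{sec:partition}

In what follows, a \emph{partition} $\cP$ of $V(G)$ has at least two parts.
Let $G/\cP$ be the multigraph obtained by identifying each part to one vertex
and discarding the edges inside parts, and let $e(\cP)=|E(G/\cP)|$.

\begin{lemma}\label{lem:cycle}
Let $G$ be critical, let $\cP$ be a partition of $V(G)$, and put $H=G/\cP$.
There is $\tau\in\R^{E(H)}$ such that, for every $\varphi\in[\tau]$, some
cycle $C$ of $H$ satisfies
\begin{equation}\label{eq:violated}
 \sum_{e\in C}\varphi(e)\ge\frac{1-\omega}2\,|C|+\frac1a.
\end{equation}
\end{lemma}

\begin{proof}
Each part induces a proper subgraph of $G$. Hence there is
$h\colon V(G)\to\Z$ whose reduction modulo $a$ is a coloring on each part. If
an edge $e$ of $H$, in its reference orientation, comes from the edge of $G$
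directed from $u$ to $v$, put $\tau(e)=(h(v)-h(u))/a-1/2$.

Let $\varphi=\tau+\nabla\theta+m$. Give each of the two orientations of every
edge the length
\[
 \ell(e)=\frac a2-b-a\bigl(\tau(e)+m(e)\bigr).
\]
Write $j_e=h(v)-h(u)+am(e)$ for the reference orientation. The two lengths
are then the integers $a-b-j_e$ and $j_e-b$, and their sum is positive.

Suppose that no cycle has negative length. Then shortest-path distances from
a fixed vertex give $\pi\colon V(H)\to\Z$ with $\nabla\pi\le\ell$ on all
oriented edges. This means that $b\le j_e+\nabla\pi(e)\le a-b$ for every edge
of $H$. Adding $\pi(X)$ to $h$ on each part $X$ yields a coloring of $G$,
which is impossible.

Thus some cycle $C$ has length at most $-1$. Since $\nabla\theta$ sums to
zero on $C$, this is \eqref{eq:violated}.
\end{proof}

\begin{theorem}\label{thm:partition}
If $G$ is critical, $\cP$ is a partition of $V(G)$, and $X\in\cP$, then
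\begin{equation}\label{eq:partition}
 \omega\,e(\cP)\ge|\cP|-1+\frac{d(X)}a.
\end{equation}
\end{theorem}

\begin{proof}
Suppose not, and choose $t\in(0,1)$ with
$\omega e(\cP)\le|\cP|-1+t\,d(X)/a$. Put $x_e=\omega-t/a$ on the edges leaving
$X$, and $x_e=\omega$ on all other edges of $G$. These numbers are positive,
and $x(E(G/\cP))\le|\cP|-1$.

Among the partitions $\cQ$ whose parts are unions of parts of $\cP$, choose
one minimizing
\[
 \lambda=\frac{x(E(G/\cQ))}{|\cQ|-1},
\]
and subject to this with the fewest parts. Then $0<\lambda\le1$. Let
$H=G/\cQ$. If $S\subseteq V(H)$ and $2\le|S|<|V(H)|$, merging the parts in
$S$ strictly increases the ratio. Therefore $x(E(H[S]))<\lambda(|S|-1)$. By
Lemma~\ref{lem:weights}, there are conductances on $H$ with
$Y(e,e)=x_e/\lambda\ge x_e$.

Take $\tau$ from Lemma~\ref{lem:cycle} and $\varphi\in[\tau]$ of least norm.
By Lemma~\ref{lem:closest}, $\varphi(e)\le(1-x_e)/2$ for every oriented edge.
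All edges of $H$ with $x_e\ne\omega$ are incident with the part containing
$X$, so a cycle $C$ has at most two of them. Hence
\[
 \sum_{e\in C}\varphi(e)\le\frac{1-\omega}2\,|C|+\frac ta
\]
for every cycle $C$, contrary to \eqref{eq:violated}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Apply Theorem~\ref{thm:partition} to the partition into singletons, with $X$
consisting of a vertex of maximum degree.
\end{proof}

\section{Critical graphs of large girth}\label{sec:girth}

Assume that Theorem~\ref{thm:main} fails for $a$ and $b$. Passing to critical
subgraphs, we obtain for every $g$ a critical graph $G$ of girth at least $g$
with
\[
 \omega|E(G)|\le|V(G)|.
\]
Note that $|E(G)|\ge|V(G)|\ge g$. Asymptotic notation refers to $g\to\infty$,
and all constants may depend on $a$ and $b$.

Choose a partition $\cP$ of $V(G)$ minimizing $e(\cP)/(|\cP|-1)$, and subject
to this with the fewest parts. Put
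\[
 H=G/\cP,\qquad N=|V(H)|,\qquad M=|E(H)|,\qquad p=\frac{N-1}M.
\]
A vertex of $H$ is \emph{merged} if its part has more than one element. A
subset of $V(H)$ is \emph{big} if it contains a merged vertex or has at least
$g$ elements. A set that is not big induces a forest in $H$.

\begin{lemma}\label{lem:quotient}
The multigraph $H$ has the following properties.
\begin{enumerate}
\item[(i)] $0<\omega-p\le1/M$, $\Delta(H)\le a$, $N\le M\le aN/2$, and
$N\to\infty$.
\item[(ii)] There are conductances with $Y(e,e)=p$ for every edge $e$.
\item[(iii)] Every nonempty proper subset $X$ of $V(H)$ satisfies
\begin{align}
 |X|-p\,e(X)&\ge d(X)/a,\label{eq:inner}\\
 \omega\bigl(e(X)+d(X)\bigr)&\ge|X|.\label{eq:outer}
\end{align}
\item[(iv)] A family of pairwise disjoint big sets has $o(N)$ members.
\end{enumerate}
\end{lemma}

\begin{proof}
Comparison with the partition into singletons gives
$p\ge(|V(G)|-1)/|E(G)|\ge\omega-1/|E(G)|$. By \eqref{eq:partition}, every
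vertex $v$ of $H$ satisfies
\[
 \frac1a\le\frac{d(\{v\})}a\le(\omega-p)M\le\frac M{|E(G)|}\le1.
\]
Thus $0<\omega-p\le1/M$, $\Delta(H)\le a$, and
$g\le|V(G)|\le|E(G)|\le aM\le a^2N/2$. Also $p<1$, so $N\le M$. This
proves~(i).

Merging the parts in a set $S$ with $2\le|S|<N$ strictly increases the ratio
defining $\cP$. Hence $p\,e(S)<|S|-1$, and (ii) follows from
Lemma~\ref{lem:weights}.

Merge the parts in $X$ and apply \eqref{eq:partition}. This gives
$\omega(M-e(X))\ge N-|X|+d(X)/a$. Since $\omega M\le N$ and $p<\omega$, we
obtain \eqref{eq:inner}. Merging the parts outside $X$ instead gives
\eqref{eq:outer}.

Let $P\in\cP$ have more than one element. Splitting $P$ into singletons does
not decrease the ratio, so $p\,|E(G[P])|\ge|P|-1$. As $p<1$, the graph $G[P]$
contains a cycle, and $|P|\ge g$. There are therefore at most
$|V(G)|/g=o(N)$ merged vertices, and (iv) follows.
\end{proof}

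Fix conductances as in (ii). A vertex is \emph{$\Lambda$-balanced} if the
conductances of any two edges incident with it differ by a factor of at most
$\Lambda$. Inequality \eqref{eq:pair} is useful only when $c_e$ and $c_f$ are
comparable, and the next lemma shows that nearby edges usually are.

\begin{lemma}\label{lem:balanced}
For every $\varepsilon>0$ there is $\Lambda\ge1$ such that, for large $g$,
all but at most $\varepsilon N$ vertices of $H$ are $\Lambda$-balanced.
\end{lemma}

\begin{proof}
For $t\in\R$, let $F_t=\{e:\log c_e>t\}$, and let $\rk F_t$ be the size of a
largest forest in $F_t$. The difference $\rk F_t-p|F_t|$ vanishes when $|t|$
is large. By the greedy algorithm for a spanning tree of maximum weight,
\[
 \int_{\R}\bigl(\rk F_t-p|F_t|\bigr)\,dt
 =\max_T\sum_{e\in T}\log c_e-p\sum_e\log c_e.
\]
The right side is at most $\log\sum_T\prod_{e\in T}c_e-p\sum_e\log c_e$,
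which is the entropy of the random spanning tree. Hence
\begin{equation}\label{eq:entropy}
 \int_{\R}\bigl(\rk F_t-p|F_t|\bigr)\,dt\le M\log2.
\end{equation}

A \emph{cluster at level $t$} is the edge set $A$ of a nontrivial component
of $(V(H),F_t)$. Write $V(A)$ for its vertex set, let $q(A)$ be the number of
edges outside $A$ with an end in $V(A)$, and put
\[
 \delta(A)=|V(A)|-1-p|A|.
\]
Then $\delta(A)\ge0$, because $p|A|$ is the expected size of $T\cap A$. The
numbers $\delta(A)$ at level $t$ sum to $\rk F_t-p|F_t|$. A vertex of $V(A)$
is \emph{mixed in $A$} if it is incident with an edge outside $A$. There are
at most $2q(A)$ such vertices.

For large $g$ we have $p\ge1/a$. If $X=V(A)$ is a proper subset of $V(H)$,
then \eqref{eq:inner} gives
\[
 \delta(A)\ge\frac{d(X)}a-1+p\bigl(e(X)-|A|\bigr)\ge\frac{q(A)}a-1.
\]
The last bound also holds when $X=V(H)$, as then $\delta(A)=p\,q(A)$. So
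$\delta(A)\ge q(A)/(2a)$ if $q(A)\ge2a$. If $A$ is a tree, then
$\delta(A)=(1-p)(|X|-1)\ge|X|/(2a)$. In both cases at most $4a\delta(A)$
vertices are mixed in $A$. Call the remaining clusters, those that contain a
cycle and have $q(A)<2a$, \emph{exceptional}.

We claim that there are $o(N)$ distinct exceptional clusters over all levels.
Any two clusters are nested or vertex-disjoint, so inclusion makes the
exceptional ones into a rooted forest. Their vertex sets are big, so this
forest has $o(N)$ leaves by Lemma~\ref{lem:quotient}(iv). Detach every node
having at least two children from its children. This divides the forest into
$o(N)$ chains.

Let $A\subset A'$ be exceptional, and put $S=V(A')\setminus V(A)$. Then
$d(S)\le q(A)+q(A')<4a$. If $S$ is not big, it induces a forest, and
\eqref{eq:outer} gives $|S|\le a\,d(S)<4a^2$. In that case
\[
 |A'\setminus A|\le q(A)+e(S)<5a^2.
\]
Cut each chain into blocks of $5a^2+1$ consecutive members, leaving at most
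$5a^2$ members over. For each block, the set $S$ defined by its smallest and
largest members is therefore big. These sets are pairwise disjoint, so there
are $o(N)$ blocks. The claim follows.

An exceptional cluster has fewer than $4a$ mixed vertices. Thus only $o(N)$
vertices are mixed in some exceptional cluster. Let $V'$ consist of the other
vertices. For a vertex $v$, let $r(v)$ be the ratio of the largest to the
smallest conductance at $v$. The levels at which $v$ is mixed in its cluster
form an interval of length $\log r(v)$. By \eqref{eq:entropy},
\[
 \sum_{v\in V'}\log r(v)\le4aM\log2\le2a^2N.
\]
Hence $\Lambda=\exp(4a^2/\varepsilon)$ has the required property.
\end{proof}

We next approximate $Y$ by a matrix that can be computed locally; for
approximations of this kind, see Lyons~\cite{Lyons}. Let $w(v)$ be the sum of
the conductances at $v$, and let $W$ be the diagonal matrix with entries
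$w(v)$. For $0<\mu\le1$, put
\[
 Y_\mu(e,f)=\sqrt{c_ec_f}\;\beta_e\T(L+\mu W)^{-1}\beta_f.
\]
Let $B$ be the matrix with columns $z_e=\sqrt{c_e}\,W^{-1/2}\beta_e$. Then
\[
 BB\T=W^{-1/2}LW^{-1/2},\qquad Y=B\T(BB\T)^+B,\qquad
 Y_\mu=B\T(BB\T+\mu I)^{-1}B.
\]
Consequently $Y-Y_\mu$ is positive semidefinite, and
\begin{equation}\label{eq:trace}
 \tr(Y-Y_\mu)=\sum_{\lambda}\frac\mu{\lambda+\mu},
\end{equation}
where $\lambda$ runs over the positive eigenvalues of $BB\T$, with
multiplicity.

\begin{lemma}\label{lem:trace}
For every $\varepsilon>0$ there is $\mu\in(0,1]$ such that
$\tr(Y-Y_\mu)\le\varepsilon N$ for large $g$.
\end{lemma}

\begin{proof}
Fix an integer $j\ge3/\varepsilon$ and put $J=(a+1)j$. The set $V(H)$ can be
divided into connected pieces with between $j$ and $J$ vertices. Indeed, root
a spanning tree, repeatedly remove a minimal full subtree with at least $j$
vertices, and add the remainder to the last piece removed. By
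Lemma~\ref{lem:balanced}, choose $\Lambda$ so that the pieces containing a
vertex that is not $\Lambda$-balanced cover at most $\varepsilon N/3$
vertices. Call the other pieces good.

Let $S$ be a good piece, and suppose that $\sum_{v\in S}w(v)\theta(v)=0$.
Then $\min_S\theta\le0\le\max_S\theta$, and connectedness gives
\[
 \max_S\theta^2\le J\sum_{e\in E(H[S])}\nabla\theta(e)^2.
\]
Moreover, $w(v)\le a\Lambda^Jc_e$ for all $v\in S$ and $e\in E(H[S])$. With
$\gamma=1/(aJ^2\Lambda^J)$, it follows that
\[
 \sum_{e\in E(H[S])}c_e\nabla\theta(e)^2
 \ge\gamma\sum_{v\in S}w(v)\theta(v)^2.
\]

Thus $\theta\T L\theta\ge\gamma\,\theta\T W\theta$ whenever $\theta$ has
weighted sum zero on each good piece and vanishes on the other pieces. These
functions form a subspace of codimension at most $2\varepsilon N/3$. Hence at
most $2\varepsilon N/3$ eigenvalues of $BB\T$ are smaller than $\gamma$. By
\eqref{eq:trace}, any $\mu\le\min\{1,\gamma\varepsilon/3\}$ suffices.
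\end{proof}

Two oriented edges are \emph{opposed along a path} if they are the first and
last edges of that path and exactly one of them agrees with its direction.
The point of the next lemma is that $\kappa$ does not depend on $\mu$.

\begin{lemma}\label{lem:opposed}
Let $e$ and $f$ be opposed along a path of length at most $R$ whose vertices
are all $\Lambda$-balanced. Let $R'\ge R$, and suppose that the vertices
within distance $R'$ of an end of $e$ induce a tree. Then
\[
 Y_\mu(e,f)\ge\kappa-\frac4\mu(1+\mu)^{-R'},
 \qquad\text{where }\ \kappa=(1-\omega)^2(2a\Lambda)^{-R}.
\]
\end{lemma}

\begin{proof}
Let $U$ be the vertex set of that tree. Reversing both edges does not change
$Y_\mu(e,f)$. We may therefore write the path as $u',u,\ldots,v,v'$, with $e$
directed from $u$ to $u'$ and $f$ from $v$ to $v'$. Possibly $u=v$. For
$S\subseteq V(H)$, let $\Gamma_S$ be the inverse of the principal submatrix
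of $L+\mu W$ indexed by $S$.

The matrix $A=I-BB\T$ is the normalized adjacency matrix of the weighted
multigraph. Its entries are nonnegative and its norm is at most one. The same
is true of its principal submatrix $A_U$. We have
\[
 Y_\mu(e,f)=\sum_{i\ge0}\frac{z_e\T A^iz_f}{(1+\mu)^{i+1}},
 \qquad
 \sqrt{c_ec_f}\;\beta_e\T\Gamma_U\beta_f
 =\sum_{i\ge0}\frac{z_e\T A_U^iz_f}{(1+\mu)^{i+1}}.
\]
The terms with $i<R'$ agree, and $z_e$ and $z_f$ have Euclidean norm at most
$\sqrt2$. So the two sums differ by at most $4(1+\mu)^{-R'}/\mu$. It remains
to show that the second is at least $\kappa$.

Let $U'$ be the vertex set of the component of $H[U]-e$ containing $u'$, and
put $h_e=c_e\Gamma_{U'}(u',u')$. For $x\in U\setminus U'$, the restriction of
the column $\Gamma_U(\cdot,x)$ to $U'$ is mapped by $\Gamma_{U'}^{-1}$ to
$c_e\Gamma_U(u,x)\mathbf 1_{u'}$. Hence
\[
 \Gamma_U(u',x)=h_e\,\Gamma_U(u,x).
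\]
Define $h_f$ in the same way at the other end of the path. Applying both
identities, we get
\begin{equation}\label{eq:product}
 \beta_e\T\Gamma_U\beta_f=(1-h_e)(1-h_f)\,\Gamma_U(u,v).
\end{equation}

The number $\Gamma_{U'}(u',u')$ is the maximum of
$2\beta_e\T\theta-\theta\T(L+\mu W)\theta$ over the functions $\theta$
supported on $U'$. It is thus at most the maximum of
$2\beta_e\T\theta-\theta\T L\theta$ over all $\theta$, which is
$\beta_e\T L^+\beta_e$. Therefore $h_e\le Y(e,e)=p<\omega$, and likewise
$h_f<\omega$.

Finally, let $i\le R-2$ be the length of the path from $u$ to $v$. The
entries of $A$ along this path are at least $1/(a\Lambda)$, and so are
$c_e/w(u)$ and $c_f/w(v)$. Keeping one term of the series for $\Gamma_U$
gives
\[
 \sqrt{c_ec_f}\;\Gamma_U(u,v)
 \ge\sqrt{\frac{c_ec_f}{w(u)w(v)}}\;\frac{A_U^i(u,v)}{(1+\mu)^{i+1}}
 \ge(2a\Lambda)^{-i-1}.
\]
Together with \eqref{eq:product}, this proves the lemma.
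\end{proof}

\section{The main theorem and consequences}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We continue with the multigraph $H$ and the conductances of
Section~\ref{sec:girth}. Take $\tau$ from Lemma~\ref{lem:cycle}, let
$\varphi\in[\tau]$ have least norm, and let $C$ be a cycle satisfying
\eqref{eq:violated}. By Lemma~\ref{lem:closest} and
Lemma~\ref{lem:quotient}(i),
\[
 0\le\sum_{e\in C}s(e)\le\frac{\omega-p}2\,|C|-\frac1a
 \le\frac{|C|}{2M}-\frac1a.
\]
It follows that
\begin{equation}\label{eq:long}
 |C|\ge\frac{2N}a
 \qquad\text{and}\qquad
 \sum_{e\in C}s(e)\le\frac12.
\end{equation}

We choose constants independent of $g$, in the following order.
\begin{enumerate}
\item Take a positive integer $R_0$ with $\omega^{1-R_0}>2aR_0$, and put
$R=2R_0$.
\item By Lemma~\ref{lem:balanced} and $\Delta(H)\le a$, take $\Lambda$ so
that at most $N/(4a)$ edges have an end within distance $R$ of a vertex that
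is not $\Lambda$-balanced. Define $\kappa$ as in Lemma~\ref{lem:opposed}.
\item By Lemma~\ref{lem:trace}, take $\mu$ with
$\tr(Y-Y_\mu)\le\kappa N/(16a)$. Then at most $N/(4a)$ diagonal entries of
$Y-Y_\mu$ exceed $\kappa/4$.
\item Take $R'\ge R$ with $4(1+\mu)^{-R'}/\mu\le\kappa/4$.
\end{enumerate}
Let $Z$ be the set of edges $e$ of $C$, oriented along $C$, such that
\begin{itemize}
\item $s(e)\le N^{-1/2}$ and $(Y-Y_\mu)(e,e)\le\kappa/4$;
\item all vertices within distance $R$ of an end of $e$ are
$\Lambda$-balanced;
\item the vertices within distance $R'$ of an end of $e$ induce a tree.
\end{itemize}
By \eqref{eq:long}, the condition on $s(e)$ excludes at most $\sqrt N$ edges.
The last condition excludes $o(N)$ edges, since $H$ has bounded degree and
$o(N)$ merged vertices, and $g\to\infty$. Hence $|Z|\ge N/a$ for large $g$.

We now find two opposed edges in $Z$. For $e\in Z$, let $S_i$ be the ball of
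radius $i$ around the tail of $e$. If $i<R_0$, then $S_{i+1}$ induces a tree,
so \eqref{eq:outer} gives
\[
 |S_{i+1}|=|S_i|+d(S_i)\ge e(S_i)+d(S_i)\ge|S_i|/\omega.
\]
Thus $e$ lies inside the ball of radius $R_0$ around at least
$\omega^{1-R_0}$ different vertices. By averaging, some ball of radius $R_0$
contains at least $\omega^{1-R_0}/a>2R_0$ edges of $Z$. This ball lies within
distance $R$ of an end of any one of these edges. It therefore induces a
tree, and its vertices are $\Lambda$-balanced.

The tree has diameter at most $2R_0$, so its edges from $Z$ do not lie on one
path. The smallest subtree containing them has at least three leaves, and the
edge at each leaf belongs to $Z$. Among three such edges, either two point
toward their leaves or two point away from them. These two edges $e$ and $f$
are opposed along a path of length at most $R$.

Lemma~\ref{lem:opposed} gives $Y_\mu(e,f)\ge3\kappa/4$. As $Y-Y_\mu$ is
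positive semidefinite and its diagonal entries at $e$ and $f$ are at most
$\kappa/4$, we have $|(Y-Y_\mu)(e,f)|\le\kappa/4$. Hence
$Y(e,f)\ge\kappa/2$. On the other hand, $c_e$ and $c_f$ differ by a factor of
at most $\Lambda^R$, and \eqref{eq:pair} gives
\[
 Y(e,f)\le2\Lambda^RN^{-1/2}.
\]
Since $N\to\infty$, this is a contradiction.
\end{proof}

The constant in the odd-cycle case is optimal up to a term of order $k^{-2}$.

\begin{proposition}\label{prop:sharp}
For every $k\ge2$ there are graphs of arbitrarily large girth with
$\mad(G)<2+1/(k-1)$ that do not map to $KG(2k+1,k)$, and hence do not map to
$C_{2k+1}$.
\end{proposition}

\begin{proof}
By Erd\H{o}s~\cite{Erdos}, there is a graph $F$ of arbitrarily large girth
and chromatic number greater than $\binom{2k+1}{k}$. Form $G$ by replacing
each edge of $F$ by a path of length $2k-1$. Since $KG(2k+1,k)$ has odd girth
$2k+1$, a homomorphism to it sends the ends of each such path to different
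vertices. It would thus properly color $F$, so none exists.

A densest subgraph of $G$ has minimum degree at least two, so it is a union
of whole paths. If it uses $m$ paths and $n$ vertices of $F$, its average
degree is
\[
 \frac{2(2k-1)m}{(2k-2)m+n}<2+\frac1{k-1}.\qedhere
\]
\end{proof}

When only the odd girth is bounded below, Theorem~\ref{thm:density} gives an
explicit statement.

\begin{corollary}\label{cor:oddgirth}
Let $k\ge2$ and $g\ge2k+1$. If $\og(G)\ge g$ and
\[
 \mad(G)<2+\frac1k-\frac{2k-2}{kg},
\]
then $G\to C_{2k+1}$.
\end{corollary}

\begin{proof}
Otherwise $G$ has a $C_{2k+1}$-critical subgraph, say with $n$ vertices and
$m$ edges. It is not bipartite, so $n\ge g$. It is not a cycle, because odd
cycles of length at least $2k+1$ map to $C_{2k+1}$. Its maximum degree is
therefore at least three, and Theorem~\ref{thm:density} gives
$2km\ge(2k+1)n-(2k-2)$. This contradicts the bound on $\mad(G)$.
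\end{proof}

Theorem~\ref{thm:density} does not use planar duality, so it also applies on
other surfaces.

\begin{corollary}\label{cor:surface}
Every projective-planar graph of girth at least $4k+2$ maps to $C_{2k+1}$. A
$C_{2k+1}$-critical graph of girth at least $4k+3$ and Euler genus at most
$\gamma$ has at most $2k(4k+3)(\gamma-1)$ vertices.
\end{corollary}

\begin{proof}
Consider a $C_{2k+1}$-critical graph with $n$ vertices, $m$ edges, girth at
least $g$, and Euler genus at most $\gamma$. Theorem~\ref{thm:density} and
Euler's formula give
\[
 (2k+1)(n-1)+2\le2km\le\frac{2kg}{g-2}\,(n-2+\gamma).
\]
This is impossible for $g=4k+2$ and $\gamma=1$. For $g=4k+3$, multiplying by
$4k+1$ gives $n-1+2(4k+1)\le2k(4k+3)(\gamma-1)$.
\end{proof}

For $k=2$ the first assertion is due to Dvo\v{r}\'ak and
Postle~\cite{DvorakPostle}, and for planar graphs it follows
from~\cite{Naserasr}. Our results do not reach the girth $4k$ in the planar
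case of Jaeger's conjecture, nor the exact coefficient in \eqref{eq:ore}. We
also do not know whether there are only finitely many $K_{a/b}$-critical
graphs of average degree at most $a/b$. A positive answer would allow odd
girth in place of girth in Theorem~\ref{thm:main}.

\end{document}
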